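\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\def\Cset{\mathbb{C}}
\def\Rset{\mathbb{R}}
\def\Tset{\mathbb{T}}
\def\Zset{\mathbb{Z}}
\def\A{\mathscr{A}}
\def\D{\mathscr{D}}
\def\M{\mathscr{M}}
\def\R{\mathscr{R}}
\def\a{\mathfrak{a}}
\def\d{\mathrm{d}}

\begin{document}

\title[Nonintegrability of Whitham and fractional KdV equations]
{Nonintegrability of periodic Whitham and fractional KdV equations near the state of rest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every analytic first integral of the periodic Whitham equation near the zero solution is a function of the mean, momentum and energy. The same holds with surface tension, and for the fractional Korteweg--de Vries equation of every non-integer order $\alpha>-1$. No period or depth is excluded, and the first integrals may be nonlocal. The obstruction appears at finite order, so it also determines the Taylor series of all smooth first integrals and rules out smooth Birkhoff coordinates. The proof uses near resonances among many short waves. We construct them by the circle method, and show by a monodromy argument that their interaction coefficients do not vanish.
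\end{abstract}
\maketitle

\section{Introduction}

This paper concerns dispersive equations
\begin{equation}
u_t=\partial_x\bigl(m(J)u+\tfrac12u^2\bigr),\qquad x\in\Tset=\Rset/2\pi\Zset,
\label{eqn:sys}
\end{equation}
where $J=-i\partial_x$ and the symbol $m$ is real and even. The choice $m(k)=|k|^\alpha$ gives the fractional Korteweg--de Vries (KdV) equation, and $m(k)=\sqrt{\tanh k/k}$ gives Whitham's model of water waves \cite{W67}. Rescaling $x,t,u$ reduces any period to $2\pi$ and lets us multiply $m$ by any nonzero constant. Equation~\eqref{eqn:sys} conserves the mean, momentum and energy,
\[
M=\langle u\rangle,\qquad P=\tfrac12\langle u^2\rangle,\qquad
H=\bigl\langle\tfrac12u\,m(J)u+\tfrac16u^3\bigr\rangle,
\]
where $\langle\cdot\rangle$ is the average over $\Tset$. We ask whether it conserves anything else, in the sense of Poincar\'e \cite{P92}.

\begin{dfn}
\label{dfn:1a}
A smooth function $F$ on a neighborhood of $0$ in the Sobolev space $H^s(\Tset)$ is a \emph{first integral} of \eqref{eqn:sys} if
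\[
\d F(u)\cdot\partial_x\bigl(m(J)u+\tfrac12u^2\bigr)=0
\]
for all trigonometric polynomials $u$ in its domain. Equation~\eqref{eqn:sys} is \emph{analytically nonintegrable} if, for all large $s$, every real-analytic first integral coincides near $0$ with $\Psi(M,P,H)$ for some analytic function $\Psi$.
\end{dfn}

A first integral on $H^s$ restricts to one on every smoother space, so nothing is lost by taking $s$ large. We do not assume that $F$ is the integral of a density, that it is translation invariant, or that it has a nonzero quadratic part.

Three fractional KdV equations are known to have infinitely many first integrals: the inviscid Burgers equation ($\alpha=0$), the Benjamin--Ono equation ($\alpha=1$) \cite{BK79} and the KdV equation ($\alpha=2$) \cite{MGK68}. The last two even have global Birkhoff coordinates \cite{GK21,KP03}. The other fractional KdV equations and the Whitham equation are generally regarded as nonintegrable; see \cite{KS15,LPS14} for background on them. To our knowledge, this had not been proved in the sense of Definition~\ref{dfn:1a} for any non-integer $\alpha$ or for the Whitham equation. The standard test of Zakharov and Schulman \cite{ZS80,ZS88} uses continuous families of exact resonances and presupposes regular kernels. On the circle the wave numbers are integers, the kernels have no regularity, and there may be no nontrivial exact resonance at all.

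We prove analytic nonintegrability for a class of symbols of non-integer order $\alpha>-1$ which contains these equations. In particular, for $-1<\alpha<3$ the three classical equations are the only periodic fractional KdV equations with a fourth analytic first integral. We also show that the Taylor series of every \emph{smooth} first integral is a series in $M,P,H$. This contrasts with finite dimensions, where a nonresonant elliptic equilibrium always has a complete set of formal first integrals. Symbols of order $\alpha\le-1$, such as that of the Benjamin--Bona--Mahony equation, and integer orders $\alpha\ge3$ are not covered.

The mechanism is as follows. With sufficiently many wave numbers of size $K$, a resonance condition can be met up to an error $K^{-B}$, for any prescribed $B$. The frequency shift caused by one more wave of small amplitude outweighs this error. Since the Taylor coefficients of $F$ grow only polynomially in $K$, the lowest term of $F$ must nearly satisfy Poincar\'e's condition for an exact resonance. These approximate conditions suffice to determine it.

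The plan of the paper is the following. Section~2 states the general result. Section~3 deals with the interaction coefficients, Section~4 derives the approximate Poincar\'e condition, and Section~5 completes the proof. Section~6 treats the fractional KdV and Whitham equations. Related work is reviewed in Appendix~A, and two computations are given in Appendices~B and~C.

\section{General Result}

Let $\omega(k)=km(k)$. We impose the following conditions.
\begin{enumerate}
\item[\bf(A1)]
There is $\alpha\in(-1,\infty)\setminus\Zset$ such that $\omega(\xi)$ is smooth for large real $\xi$ and, for every $r\ge0$,
\[
\omega^{(r)}(\xi)=(1+o(1))\,\omega_0^{(r)}(\xi)\quad\text{as }\xi\to+\infty,
\qquad\text{where }\omega_0(\xi)=\xi|\xi|^\alpha.
\]
\item[\bf(A2)]
If $\alpha<0$, then $\omega'(\xi)-(1+\alpha)m(\xi)=o(1/\xi)$ as $\xi\to+\infty$, and $m(k)\ne0$ for all $k\in\Zset\setminus\{0\}$.
\end{enumerate}

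On functions $u=\sum_{k\ne0}u_ke^{ikx}$ of zero mean, \eqref{eqn:sys} reads
\[
u_t=iY(u),\qquad Y(u)=\omega(J)u+\tfrac12Ju^2.
\]
Consider formal series
\[
F=\sum_{d\ge0}F_d,\qquad
F_d=\sum_{k_1,\ldots,k_d\ne0}F(k_1,\ldots,k_d)\,u_{k_1}\cdots u_{k_d},
\]
with symmetric complex coefficients. Each $F_d$ is defined on complex trigonometric polynomials of zero mean. We call $F$ a \emph{formal first integral} if $\d F\cdot Y=0$ in every degree. We call it \emph{tempered} if
\begin{equation}
|F(k_1,\ldots,k_d)|\le C_d\max_j|k_j|^{sd}
\label{eqn:temp}
\end{equation}
with some $s$ independent of $d$ and arbitrary constants $C_d$. We always take $s\ge1+|\alpha|$. The series satisfying \eqref{eqn:temp} with a given $s$ then form an algebra containing $P$ and $H$.

\begin{thm}
\label{thm:formal}
Under {\rm(A1)} and {\rm(A2)}, every tempered formal first integral is a formal power series in $P$ and $H$.
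\end{thm}

The proof occupies Sections~3--5. We first deduce the main result.

\begin{thm}
\label{thm:main}
Suppose that {\rm(A1)} and {\rm(A2)} hold, and let $F$ be a smooth first integral of \eqref{eqn:sys} near $0\in H^s(\Tset)$, $s\ge1+|\alpha|$. Then the Taylor series of $F$ at $0$ equals $\Psi(M,P,H)$ for a formal power series $\Psi$. If $F$ is analytic, then $\Psi$ converges. Thus \eqref{eqn:sys} is analytically nonintegrable.
\end{thm}

\begin{proof}
Write $u=c+v$ with $c=M(u)$, so that $v_t=i(Y(v)+cJv)$. Expand the Taylor series as $\sum_jc^jF^{(j)}(v)$. The derivatives of $F$ are bounded multilinear forms on $H^s$, so each $F^{(j)}$ is tempered. Moreover,
\[
\d F^{(j)}\cdot Y+\d F^{(j-1)}\cdot Jv=0,\qquad F^{(-1)}=0.
\]
Series in $P(v),H(v)$ are translation invariant. By induction and Theorem~\ref{thm:formal}, every $F^{(j)}$ is such a series. Since $P(v)$ and $H(v)$ are polynomials in $M(u),P(u),H(u)$ without constant terms, the first assertion follows.

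Let $F$ be analytic. Choose $k,l\ge1$ with $m(k)\ne m(l)$, and restrict to $u=c+a\cos kx+b\cos lx$. The germ $(M,P,H):(\Cset^3,0)\to(\Cset^3,0)$ is finite, because for $c=0$ the quadratic parts of $P$ and $H$ have no common zero except the origin. Hence $\Cset\{c,a,b\}$ is a free module of finite rank over $\Cset\{M,P,H\}$. It has a basis containing $1$, which remains a basis after completion. So $\Psi$ is the coefficient of $1$ in the expansion of $F$ in this basis, and it converges.
\end{proof}

\begin{rmk}
\label{rmk:2a}
By Theorem~$\ref{thm:formal}$, the quadratic parts of smooth first integrals on the zero-mean subspace of $H^s$ span a space of dimension two. Hence that subspace has no smooth Birkhoff coordinates near $0$: the actions would be first integrals with infinitely many independent quadratic parts.
\end{rmk}

\section{Interaction of Short Waves}

Throughout, $n\ge6$ is even and $[n]=\{1,\ldots,n\}$.

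\subsection{The homogeneous limit}
Let $\M$ be the set of $\xi\in\Rset^n$ such that the $|\xi_j|$ are nonzero and distinct and
\[
\sum_j\xi_j=0,\qquad\sum_j\omega_0(\xi_j)=0.
\]
The numbers $\omega_0'(\xi_j)=(1+\alpha)|\xi_j|^\alpha$ are distinct. So $\M$ is an analytic manifold on which any $n-2$ of the $\xi_j$ are local coordinates. For $T\subset[n]$ put
\[
\xi_T=\sum_{j\in T}\xi_j,\qquad\Delta_T=\sum_{j\in T}\omega_0(\xi_j)-\omega_0(\xi_T).
\]
We identify a rooted binary tree $\mathcal T$ with leaf set $U$ with the family of sets $T\subsetneq U$, $|T|\ge2$, of leaves descending from a vertex. Define
\[
\Gamma_U=\sum_{\mathcal T}\prod_{T\in\mathcal T}\frac{\xi_T}{\Delta_T}.
\]
On $\M$ the ratio $\xi_T/\Delta_T$ is unchanged when $T$ is replaced by its complement. Hence $A:=\Gamma_{[n]\setminus\{j\}}$ is independent of $j$ there. It is the sum, over trivalent trees with leaves $1,\ldots,n$, of the products of these ratios over the $n-3$ internal edges.

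Put $\kappa=-\alpha$ if $\alpha>0$ and $\kappa=2\alpha$ if $\alpha<0$, and let $\Sigma(\xi)=\sum_j\xi_j|\xi_j|^\kappa$. We call $\xi\in\M$ \emph{good} if
\begin{enumerate}
\item[(i)] exactly half of the $\xi_j$ are positive;
\item[(ii)] $\xi_T\ne0$ and $\Delta_T\ne0$ whenever $2\le|T|\le n-2$;
\item[(iii)] $\Sigma(\xi)\ne0$, unless $\alpha=-1/2$;
\item[(iv)] $A(\xi)\ne0$.
\end{enumerate}
If $\xi$ is good, so is $-\xi$.

\begin{lem}
\label{lem:good}
Good points exist for every even $n\ge6$.
\end{lem}

\begin{proof}
\emph{Step 1.} Conditions (ii) and (iii) hold on an open dense subset of $\M$. Indeed, a normal vector to $\M$ has components $a+b\omega_0'(\xi_j)$, which are all equal or all distinct. For $2\le|T|\le n-2$, the gradients of $\xi_T$ and, where $\xi_T\neq0$, of $\Delta_T$ are nonzero and have two zero components. So they are not normal. If $\alpha\ne-1/2$, then $\kappa\notin\{-1,0,\alpha\}$. A nontrivial combination of $1,x^\alpha,x^\kappa$ has at most two positive zeros, so the gradient of $\Sigma$ is not normal either.

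\emph{Step 2.} Let $S=\{1,2,3\}$ and $S'=[n]\setminus S$. We find $\xi^*\in\M$ satisfying (i) such that $S,S'$ are precisely the nonempty proper sets $T$ with $\xi^*_T=0$.

Take $(\xi_1,\xi_2,\xi_3)=(3,-1,-2)$, so that $\sum_S\omega_0(\xi_j)$ has the sign of $\alpha$. With $p=n/2-1$, take $p$ of the other entries equal to $1/p$ and the remaining $p-1$ equal to $-1/(p-1)$. Then $\xi_{S'}=0$, and $\sum_{S'}\omega_0(\xi_j)=p^{-\alpha}-(p-1)^{-\alpha}$ has the sign of $-\alpha$. Perturb the entries in $S'$ to make their moduli distinct, keeping $\xi_{S'}=0$, and rescale them so that $\sum_j\omega_0(\xi_j)=0$. By the gradient argument of Step~1, no $\xi_j$ with $j\in S'$ is locally constant when the two sums over $S'$ are fixed. So we can also avoid the moduli $1,2,3$, and we obtain a point of $\M\cap\{\xi_S=0\}$.

The normal vectors to this manifold have components $a+b\omega_0'(\xi_j)$ on $S$ and $a'+b\omega_0'(\xi_j)$ on $S'$. The gradient of $\xi_T$ has this form only if $b=0$, that is, only if $T\in\{\emptyset,S,S',[n]\}$. A further perturbation gives $\xi^*$.

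\emph{Step 3.} For $U=S$ or $S'$, the meromorphic germ of $\Gamma_U$ at $(\xi_j^*)_{j\in U}$ is not zero. To see this, continue it to the complement in $\Cset^U$ of the distinct hyperplanes $\xi_T=0$, $\emptyset\ne T\subsetneq U$. For each $T$ take a loop winding once around $\xi_T=0$ and zero times around the other hyperplanes. Its monodromy $\mu_T$ multiplies $\omega_0(\xi_T)$ by $e^{2\pi i\alpha}\ne1$ and fixes $\omega_0(\xi_{T'})$ for $T'\ne T$. For $|T|\ge2$ it therefore changes the factor $\xi_T/\Delta_T$ and no other factor. No binary tree contains all the sets of a different one. Hence, for any fixed tree $\mathcal T$,
\[
\prod_{T\in\mathcal T}(\mu_T-1)\,\Gamma_U=\prod_{T\in\mathcal T}\Bigl((\mu_T-1)\frac{\xi_T}{\Delta_T}\Bigr)\not\equiv0.
\]
The projection $\M\to\Rset^U$ is a submersion, so $\Gamma_U$ is also a nonzero germ on $\M$.

\emph{Step 4.} Separating the trees that have an edge dividing $S$ from $S'$, we get
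\[
A=A_1+\frac{\Gamma_S\Gamma_{S'}\,\xi_S}{\sum_{j\in S}\omega_0(\xi_j)-\xi_S^{1+\alpha}}\qquad(\xi_S>0),
\]
where $A_1$ is meromorphic on $\M$ at $\xi^*$. If $A$ vanished identically near $\xi^*$ on the side $\xi_S>0$, then $\xi_S^{1+\alpha}$ would extend meromorphically across $\xi_S=0$. This is impossible since $\alpha\notin\Zset$. With Step~1, the lemma follows.
\end{proof}

\subsection{Coupling to a fixed mode}
Fix a good point $\xi$ and an integer $q\ne0$. Consider a sequence $K\to\infty$ and $k=k(K)\in\Zset^n$ with
\begin{equation}
\frac kK\to\xi,\qquad\sum_{j=1}^nk_j=-q,\qquad
\delta:=\sum_{j=1}^n\omega(k_j)+\omega(q)=O(K^{-2}).
\label{eqn:seq}
\end{equation}
Constants in $O(\cdot)$ and $\lesssim$ may depend on everything except $K$. Put
\[
k_{n+1}=q,\qquad\Lambda=K^{-\alpha(n-3)}.
\]
For $T\subset[n+1]$ let $k_T=\sum_Tk_j$ and $\omega_T=\sum_T\omega(k_j)$. Starting from $u_{\{j\}}=1$, define
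\begin{equation}
g_T=\frac12\sum_{\emptyset\ne T'\subsetneq T}u_{T'}u_{T\setminus T'}\quad(|T|\le n),\qquad
u_T=\frac{k_T\,g_T}{\omega_T-\omega(k_T)}\quad(2\le|T|\le n-1).
\label{eqn:rec}
\end{equation}
By (ii), the denominator is of exact order $K^{1+\alpha}$ unless $T$ or its complement is $\{j,n+1\}$. In those cases it equals
\begin{equation}
\pm\bigl(\omega(q)-(1+o(1))\,q\omega'(k_j)\bigr)+O(\delta),
\label{eqn:den}
\end{equation}
with the plus sign for $T=\{j,n+1\}$. This is bounded away from zero by (A1) and (A2). The interaction coefficients are
\[
\A_j=g_{[n+1]\setminus\{j\}},\qquad\A=\A_{n+1}.
\]

\begin{lem}
\label{lem:amp}
We have $\A_j-\A=O(|\delta|\Lambda K)$ and $|\A|\gtrsim\Lambda K^{-|\alpha|}$.
\end{lem}

\begin{proof}
Each $\A_j$ is a sum over the trivalent trees with $n+1$ leaves. An internal edge contributes $k_T/(\omega_T-\omega(k_T))$, where $T$ is the side not containing $j$. Of the $n-2$ edges at most one is exceptional, and it contributes $O(K)$. So each tree contributes $O(\Lambda K)$. Replacing $T$ by its complement amounts to subtracting $\delta$ from the denominator. This proves the first estimate.

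For $j\le n$ we have $g_{[n]\setminus\{j\}}=\Lambda(A(\xi)+o(1))$, and
\[
\A=\sum_{j=1}^nu_{[n]\setminus\{j\}}+O(\Lambda K^{-\alpha}).
\]
If $\alpha>0$, then \eqref{eqn:den} gives
\[
\A=-\Lambda K^{1-\alpha}\Bigl(\frac{A(\xi)\Sigma(\xi)}{(1+\alpha)q}+o(1)\Bigr).
\]
If $\alpha<0$, the leading terms cancel, and we show in Appendix~B that
\begin{equation}
\frac{\A}{\Lambda A(\xi)}=\frac{(1-\alpha)(n-2)q}{\omega(q)}+o(1)
+K^{1+2\alpha}\Bigl(\frac{(1+\alpha)^2q^2}{\omega(q)^3}\Sigma(\xi)+o(1)\Bigr).
\label{eqn:soft}
\end{equation}
The last term dominates for $\alpha>-1/2$ and the first for $\alpha<-1/2$. For $\alpha=-1/2$, condition (i) gives $\Sigma(\xi)=0$, so the first term dominates again.
\end{proof}

\subsection{The frequency shift}
To detune the resonance we add a wave with wave number close to $K\xi_0$. Put
\[
\tau_0(x,\xi_0)=x\sum_\pm\frac{x\pm\xi_0}{\omega_0(x)\pm\omega_0(\xi_0)-\omega_0(x\pm\xi_0)}.
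\]

\begin{lem}
\label{lem:twist}
Let $\xi$ be good and $R\ge1$. There is $\xi_0>0$ such that $\sum_j\tau_0(\xi_j,\xi_0)\ne0$ and
\begin{equation}
\sum_{j\in T}\omega_0(\xi_j)+h\omega_0(\xi_0)-\omega_0(\xi_T+h\xi_0)\ne0
\label{eqn:gen}
\end{equation}
for all $T\subset[n]$ and integers $h$ with $1\le|h|\le R$, except when $T\in\{\emptyset,[n]\}$ and $|h|=1$.
\end{lem}

\begin{proof}
Note that $\omega_0(a)+\omega_0(b)\ne\omega_0(a+b)$ if $ab(a+b)\ne0$. Take $i$ with $\xi_i>0$. All terms of $\sum_j\tau_0(\xi_j,\xi_0)$ but one are analytic at $\xi_0=\xi_i$. For $\xi_0>\xi_i$ the remaining term is $\xi_i/(\varphi(\xi_0)-(\xi_0-\xi_i)^\alpha)$, where $\varphi$ is analytic at $\xi_i$. Since $\alpha\notin\Zset$, the sum is nonzero on some interval.

If the left side of \eqref{eqn:gen} vanishes on an interval, differentiation gives $|\xi_T+h\xi_0|=\xi_0$ there. Then $\xi_T=0$ and $|h|=1$, which is the excluded case. So each condition \eqref{eqn:gen} removes only a closed nowhere dense set.
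\end{proof}

\section{First Integrals at Near Resonances}

Let $F=F_d+F_{d+1}+\cdots$, $d\ge1$, be a formal first integral satisfying \eqref{eqn:temp}. The equation $\d F\cdot Y=0$ in degree $d$ gives
\begin{equation}
F(l_1,\ldots,l_d)=0\quad\text{unless}\quad\omega(l_1)+\cdots+\omega(l_d)=0.
\label{eqn:lin}
\end{equation}
Fix $Q\ge1$ and $v=\sum_{1\le|l|\le Q}v_le^{ilx}$ with all $v_l\in\Cset\setminus\{0\}$. Define
\[
\sigma(k)=k\frac{\partial^2F_d}{\partial u_k\partial u_{-k}}(v),\qquad
\gamma_q=\frac q{v_q}\frac{\partial F_d}{\partial u_{-q}}(v)\quad(1\le|q|\le Q).
\]
The function $\sigma$ is odd and $\sigma(k)=O(|k|^{sd+1})$. Fix an integer $b\ge2s+9+|\alpha|$ and put $B=3bd$. It is essential that $B$ does not depend on $n$.

\begin{prop}
\label{prop:res}
Let $\xi\in\Rset^n$ be good and $1\le|q|\le Q$. There is $\eta>0$ such that, for all large $K$,
\begin{equation}
\Bigl|\sum_{j=1}^n\sigma(k_j)+\gamma_q\Bigr|\le\frac1K
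\label{eqn:res}
\end{equation}
whenever $k\in\Zset^n$ satisfies
\[
|k_j-K\xi_j|<\eta K,\qquad\sum_jk_j=-q,\qquad
0<\Bigl|\sum_j\omega(k_j)+\omega(q)\Bigr|\le3K^{-B}.
\]
\end{prop}

\begin{proof}
It suffices to show that the left side of \eqref{eqn:res} is $O(K^{-2})$ along every sequence \eqref{eqn:seq} with $0<|\delta|\le3K^{-B}$. Put $R=2bn$, take $\xi_0$ from Lemma~\ref{lem:twist}, and let $k_0=\lfloor K\xi_0\rfloor$.

\emph{Step 1: divisors.}
Introduce variables $z_j$ ($j\in[n]$), $w_\pm$ and $y_l$ ($1\le|l|\le dQ$), with wave numbers $k_j$, $\pm k_0$ and $l$. Put $I=w_+w_-$. We work in the finite-dimensional commutative algebra defined by
\[
z_j^2=0,\qquad w_\pm^{R+1}=0,\qquad y^\mu=0\ \text{ if }\ \sum_l|l|\mu_l>dQ.
\]
For a monomial $\a$, let $k_\a$ be the sum of the wave numbers of its factors, and $\omega_\a$ the sum of the values of $\omega$ at them. Put $\Delta_\a=\omega_\a-\omega(k_\a)$. We write $k_\mu,\omega_\mu$ when $\a=y^\mu$, and $z^T=\prod_{j\in T}z_j$. For $\a=z^Tw_+^{a_+}w_-^{a_-}y^\mu$ put
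\[
t=|T|,\qquad h=a_+-a_-,\qquad e=a_++a_-+|\mu|.
\]

By (ii) and \eqref{eqn:gen}, $|\Delta_\a|\gtrsim K^{1+\alpha}$ unless $(t,h)$ is in one of the two lists
\[
(0,0),\ (0,\pm1),\ (1,0)\qquad\text{and}\qquad(n,0),\ (n,\pm1),\ (n-1,0).
\]
For the first list $\Delta_\a$, and for the second $\Delta_\a-\delta$, is either independent of $K$ or of the form $c+\omega(k')-\omega(k'+p)$. Here $k'=\pm k_j$ with $0\le j\le n$, while $c\in\Rset$ and $p\in\Zset$ are independent of $K$. By (A1), the last expression is $\gtrsim K^{\min(\alpha,0)}$ in modulus unless $c=p=0$. So for large $K$ each monomial of degree at least two with $k_\a\ne0$ is of one of three kinds.
\begin{itemize}
\item \emph{Resonant}: $\Delta_\a=0$. These are $z_jI^ry^\mu$ and $w_\pm I^ry^\mu$ with $k_\mu=\omega_\mu=0$, and $I^ry^\mu$ with $\omega_\mu=\omega(k_\mu)$. We associate with them the variables $\zeta_\a=z_j$, $w_\pm$ and $y_{k_\mu}$, respectively.
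\item \emph{Critical}: $(t,h)$ is in the second list and $\Delta_\a=\delta$. For $t=n-1$ this means $k_\mu=q$ and $\omega_\mu=\omega(q)$.
\item \emph{Nonresonant}: $|\Delta_\a|\ge K^{-1}$.
\end{itemize}

\emph{Step 2: an approximate solution.}
We construct
\[
\Phi=\sum_{k_\a\ne0}\Phi_\a\,\a\,e^{ik_\a x},\qquad
\D=\D_0+\D_1,\qquad
\D_1=\sum_{\a\text{ resonant}}c_\a\,\a\,\frac{\partial}{\partial\zeta_\a},
\]
where $\D_0\a=\omega_\a\a$, and $\Phi_\a=1$ if $\a$ is a single variable. The derivation $\D_1$ respects the defining relations of the algebra, and it preserves $T,h,k_\a,\omega_\a$. The residual $\R=Y(\Phi)-\D\Phi$ has coefficients
\[
\R_\a=-\Delta_\a\Phi_\a+k_\a[\tfrac12\Phi^2]_\a-[\D_1\Phi]_\a,
\]
which vanish if $k_\a=0$ or $\deg\a=1$. We proceed by induction on the degree. For nonresonant $\a$, choose $\Phi_\a$ so that $\R_\a=0$. For resonant $\a$, put $\Phi_\a=0$ and choose $c_\a$ so that $\R_\a=0$. For critical $\a$, put $\Phi_\a=0$. Then $\R$ contains only critical monomials.

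The same induction gives $c_\a=O(K^{2(\deg\a-1)-1})$ and
\begin{equation}
|\Phi_\a|+|\R_\a|\lesssim
\begin{cases}
K^{2e-2},&t=0,\\
K^{-\alpha(t-1)+2e},&1\le t\le n-2,\\
\Lambda K^{2e+2},&t=n-1,\\
\Lambda K^{2e+4},&t=n.
\end{cases}
\label{eqn:bounds}
\end{equation}
To check this, let $\beta$ be the bound claimed for $\a$, and note that $k_\a=O(K)$. The known terms of $[\D_1\Phi]_\a$ are $O(\beta/K)$. So are the terms of $k_\a[\Phi^2]_\a$ in which one factor contains no $z_j$. This gives the bound for $c_\a$, and division by a nonresonant $\Delta_\a$ costs at most $K$. The terms in which both factors contain some $z_j$ occur only for $t\ge2$. For $t\le n-2$ they are $O(\beta K^{1+\alpha})$, while $|\Delta_\a|\gtrsim K^{1+\alpha}$. For $t\ge n-1$ they are $O(\beta/K)$. This proves \eqref{eqn:bounds}.

If $\zeta$ is $z_j$ or $y_l$ and has wave number $p$, then
\[
c_{\zeta I}=\tau(p):=p\sum_\pm\frac{p\pm k_0}{\omega(p)\pm\omega(k_0)-\omega(p\pm k_0)}.
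\]
Also $c_{w_-I}=-c_{w_+I}$, since $\omega$ is odd. We have $\tau(k_j)=K^{1-\alpha}(\tau_0(\xi_j,\xi_0)+o(1))$. For fixed $l$, both denominators in $\tau(l)$ equal $\omega(l)-(1+o(1))\,l\omega'(k_0)$. Their ratio tends to $1$ and their moduli are $\gtrsim K^\alpha$, so $\tau(l)=o(K^{1-\alpha})$. By Lemma~\ref{lem:twist},
\begin{equation}
\tau_\mu:=\sum_{j=1}^n\tau(k_j)+\sum_l\mu_l\tau(l)\quad\text{satisfies}\quad|\tau_\mu|\gtrsim K^{1-\alpha}.
\label{eqn:tau}
\end{equation}

\emph{Step 3: division by the frequency shift.}
The coefficients of $\Phi$ are nilpotent, so we may substitute it in $\d F\cdot Y=0$. We obtain
\[
\D(F(\Phi))+\d F(\Phi)\cdot\R=0.
\]
Let $V$ be the span of the monomials $z^{[n]}I^ry^\mu$ with $\omega_\mu=\omega(q)$. Let $G$ and $\Theta$ be the components in $V$ of $F(\Phi)$ and $\d F(\Phi)\cdot\R$, with coefficients $G_{r\mu}$ and $\Theta_{r\mu}$. Since $\D_0=\delta$ on $V$,
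\begin{equation}
(\delta+\D_1)G+\Theta=0.
\label{eqn:hom}
\end{equation}
Put $\rho=K^{-b}$ and give $V$ the norm $\|G\|=\sum|G_{r\mu}|\rho^{r+2|\mu|}$.

A critical monomial contains at least $n-1$ of the $z_j$. Hence only terms of $\d F(\Phi)$ containing at most one $z_j$ contribute to $\Theta$. By \eqref{eqn:temp} and \eqref{eqn:bounds},
\[
|\Theta_{r\mu}|\lesssim\Lambda K^{2s+4}K^{(s+2)(2r+|\mu|)},\qquad
|G_{r\mu}|\lesssim K^{bn}K^{(s+2)(2r+|\mu|)}.
\]
Write $G=G'+G''$, where $G''$ consists of the terms with $r=R$. Since $K^{2s+4}\rho\le K^{-1}$, we get
\begin{equation}
\|\Theta\|\lesssim\Lambda K^{2s+4},\qquad\|G''\|\lesssim K^{bn-R}\le\Lambda.
\label{eqn:norms}
\end{equation}

The part of $\D_1$ on $V$ that raises $r$ by $r'$ and $|\mu|$ by $j$ has norm $O((K^4\rho)^{r'+2j})$. This is $O(K^8\rho^2)$ unless $(r',j)=(1,0)$. The part with $(r',j)=(1,0)$ multiplies $z^{[n]}I^ry^\mu$ by $\tau_\mu I$. Thus \eqref{eqn:tau} and \eqref{eqn:hom} yield
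\[
K^{1-\alpha}\rho\,\|G'\|\lesssim\|\Theta\|+(|\delta|+K^8\rho^2)\|G\|.
\]
The factor $|\delta|+K^8\rho^2$ is $o(K^{1-\alpha}\rho)$. Using \eqref{eqn:norms}, we conclude that
\begin{equation}
\|G\|\lesssim\Lambda K^{2b}.
\label{eqn:G}
\end{equation}

\emph{Step 4: the lowest terms.}
Consider the terms of $\Theta$ with $r=0$. They come from the critical monomials $z^{[n]\setminus\{j\}}y^\mu$, for which $k_\mu=q$, and $z^{[n]}y^\mu$. Since $\d F(\Phi)$ has no terms of degree below $d-1$, we have $\Theta_{0\mu}=0$ for $|\mu|<d-1$. For $|\mu|=d-1$, only $z^{[n]\setminus\{j\}}y_q$ and $z^{[n]}$ contribute. These monomials have no resonant divisors, so on their divisors the recursion of Step~2 is \eqref{eqn:rec}. Their residuals are therefore $-k_j\A_je^{-ik_jx}$ and $-q\A e^{-iqx}$. Hence
\begin{equation}
\sum_{|\mu|=d-1}\Theta_{0\mu}y^\mu
=-y_q\sum_{j=1}^nk_j\A_j\frac{\partial^2F_d}{\partial u_{k_j}\partial u_{-k_j}}(y)
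-q\A\frac{\partial F_d}{\partial u_{-q}}(y).
\label{eqn:low}
\end{equation}
Here $y$ stands for $\sum y_le^{ilx}$, and all monomials on the right satisfy $\omega_\mu=\omega(q)$ by \eqref{eqn:lin}.

Modulo $I$, the operator $\D_1$ raises $|\mu|$. Since $\delta\ne0$, equation \eqref{eqn:hom} gives successively $G_{0\mu}=0$ for $|\mu|<d-1$, and then $\Theta_{0\mu}=-\delta G_{0\mu}$ for $|\mu|=d-1$. By \eqref{eqn:G}, the coefficients in \eqref{eqn:low} are $O(|\delta|\Lambda K^{2bd})$.

No monomial of degree $d-1$ in the $y_l$ with $|l|\le Q$ vanishes in our algebra, so we can evaluate \eqref{eqn:low} at $y=v$. We replace $\A_j$ by $\A$ and divide by $v_q\A$, using Lemma~\ref{lem:amp} and the bound on $\sigma$. The result is
\[
\Bigl|\sum_j\sigma(k_j)+\gamma_q\Bigr|\lesssim|\delta|K^{2bd+|\alpha|}=O(K^{-2}).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:formal}}

The near resonances are supplied by the following lemma of Waring type, proved in Appendix~C.

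\begin{lem}
\label{lem:war}
For every $B>0$ there is $L_0=L_0(B,\alpha)$ with the following property. Let $L\ge L_0$, let $\xi_1,\ldots,\xi_L\in\Rset$ have distinct nonzero moduli, and let $\eta,W>0$. If $K$ is large, then for every $(N,E)\in\Zset\times\Rset$ within distance $W$ of $(K\sum\xi_j,\,K^{1+\alpha}\sum\omega_0(\xi_j))$ there are integers $k_1,\ldots,k_L$ with
\[
|k_j-K\xi_j|<\eta K,\qquad\sum_jk_j=N,\qquad0<\sum_j\omega(k_j)-E<K^{-B}.
\]
\end{lem}

Let $F,Q,v,B$ be as in Section~4. Choose an even $L\ge L_0$, put $n=3L$, and take a good point $\xi\in\Rset^n$. Take $\eta$ so that Proposition~\ref{prop:res} applies to $\pm\xi$ and to all $q$ with $1\le|q|\le Q$. Split $[n]$ into three blocks $T_1,T_2,T_3$ of size $L$. Choose $X_1,X_2,X_3\in\Zset\times\Rset$ with zero sum and
\[
X_i=\Bigl(K\xi_{T_i},\ K^{1+\alpha}\sum_{j\in T_i}\omega_0(\xi_j)\Bigr)+O(1).
\]
For each $x$ in a large fixed ball of $\Zset\times\Rset$, choose integers $(k_j)_{j\in T_i}$ representing $X_i+x$ as in Lemma~\ref{lem:war}, and put $\phi_i(x)=\sum_{j\in T_i}\sigma(k_j)$. For each $K$ the functions $\phi_i$ are bounded. The three errors in frequency add up to a number in $(0,3K^{-B})$. So Proposition~\ref{prop:res} gives
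\begin{equation}
|\phi_1(x_1)+\phi_2(x_2)+\phi_3(x_3)+\gamma_q|\le1/K
\quad\text{if }x_1+x_2+x_3=-(q,\omega(q)).
\label{eqn:pex}
\end{equation}
Applying it also to $-\xi,-k,-q$ and using that $\sigma$ is odd, we find $\gamma_{-q}=-\gamma_q$.

Let $\phi=\phi_1-\phi_1(0)$. Comparing \eqref{eqn:pex} for $(x_1,x_2)=(x+x',0)$ and $(x,x')$, we get
\[
\phi_1(x+x')-\phi_1(x)=\phi_2(x')-\phi_2(0)+O(1/K).
\]
Subtracting the case $x=0$ gives
\[
\phi(x+x')=\phi(x)+\phi(x')+O(1/K).
\]
The bounded function $\psi(E)=\phi(0,E)-E\phi(0,1)$ on $[0,1)$ thus satisfies
\[
2\psi(E)=\psi(2E\bmod1)+O(1/K).
\]
Taking suprema, we obtain $\psi=O(1/K)$. Consequently
\[
\phi(N,E)=N\phi(1,0)+E\phi(0,1)+O(1/K)
\]
on bounded sets.

Now take $x_2=x_3=0$ in \eqref{eqn:pex}. The vector $(\gamma_q)_{1\le|q|\le Q}$ is within $O(1/K)$ of the span of the vectors $(q)$, $(\omega(q))$ and $(1)$. None of these depends on $K$, so $(\gamma_q)$ lies in the span. Since it is odd, $\gamma_q=\lambda_1q+\lambda_2\omega(q)$. In other words,
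\begin{equation}
\frac{\partial F_d}{\partial u_{-q}}(v)=\bigl(\lambda_1(v)+\lambda_2(v)m(q)\bigr)v_q,\qquad1\le|q|\le Q.
\label{eqn:grad}
\end{equation}

Restrict $F_d$ to the modes $|q|\le Q$. By \eqref{eqn:grad}, which holds on a dense set, $F_d$ is annihilated by $u_q\partial/\partial u_q-u_{-q}\partial/\partial u_{-q}$. So it is a polynomial in the products $u_qu_{-q}$. In these variables its gradient lies in the span of the constant vectors $(1)$ and $(m(q))$. Hence $F_d=\Psi_d(P,H_2)$ for a homogeneous polynomial $\Psi_d$, where
\[
P=\sum_{q>0}u_qu_{-q},\qquad H_2=\sum_{q>0}m(q)u_qu_{-q}.
\]
For large $Q$ these two forms are independent, so $\Psi_d$ does not depend on $Q$.

Since $H_2$ is the quadratic part of $H$, the formal first integral $F-\Psi_d(P,H)$ starts in degree at least $d+1$. It satisfies \eqref{eqn:temp} with the same $s$. Subtracting the constant term and proceeding by induction on $d$, we obtain Theorem~\ref{thm:formal}.\qed

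\section{Examples}

\subsection{Fractional KdV equations}
Consider
\begin{equation}
u_t=\partial_x\bigl(|J|^\alpha u+\tfrac12u^2\bigr),
\label{eqn:fkdv}
\end{equation}
where the value of the symbol at $k=0$ is irrelevant.

\begin{prop}
For every non-integer $\alpha>-1$ and every period, equation \eqref{eqn:fkdv} is analytically nonintegrable and has no smooth Birkhoff coordinates near $0$. For $-1<\alpha<3$, it has an analytic first integral near $0$ that is functionally independent of $M,P,H$ if and only if $\alpha\in\{0,1,2\}$.
\end{prop}

\begin{proof}
Here $\omega=\omega_0$, so (A1) and (A2) hold, and we apply Theorem~\ref{thm:main} and Remark~\ref{rmk:2a}. For $\alpha=0$ the functional $\langle u^4\rangle$ is a fourth integral. For $\alpha=1,2$ there are the classical polynomial conservation laws \cite{BK79,MGK68}.
\end{proof}

\subsection{Whitham equations}
For depth $h>0$ and surface tension $\beta\ge0$, let
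\begin{equation}
m(k)=\sqrt{(1+\beta k^2)\frac{\tanh hk}{k}}.
\label{eqn:whi}
\end{equation}

\begin{prop}
For every $h>0$, every $\beta\ge0$ and every period, equation \eqref{eqn:sys} with the symbol \eqref{eqn:whi} is analytically nonintegrable and has no smooth Birkhoff coordinates near $0$.
\end{prop}

\begin{proof}
A change of period changes $h,\beta$ and multiplies $m$ by a constant. If $\beta=0$, then $m>0$, and $m(\xi)-\xi^{-1/2}$ decays exponentially with all its derivatives. So (A1) and (A2) hold with $\alpha=-1/2$. If $\beta>0$, then $m(\xi)/\sqrt\beta$ differs in the same way from $\xi^{1/2}(1+\beta^{-1}\xi^{-2})^{1/2}$. So $m/\sqrt\beta$ satisfies (A1) with $\alpha=1/2$.
\end{proof}

\begin{rmk}
For smooth first integrals we determine only the Taylor series. Additional first integrals that are flat at $0$ are not excluded.
\end{rmk}

\appendix

\section{Earlier work related to \eqref{eqn:sys}}

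In Poincar\'e's method \cite{P92}, each resonance with a nonzero coefficient imposes a linear condition on the gradient of the leading term of a first integral. See \cite{K96} for an account and extensions. Siegel \cite{S41} used very small divisors to exclude convergent integrals near equilibria of suitably chosen Hamiltonians. Proposition~\ref{prop:res} draws on both ideas, and Step~2 of its proof is a partial Birkhoff normalization.

Zakharov and Schulman \cite{ZS80,ZS88} carried Poincar\'e's method over to wave systems. They showed that the symbol of the quadratic part of an invariant must be additive on every resonance manifold where the scattering amplitude is nonzero. This is the closest earlier work, and \eqref{eqn:res} is an approximate form of their condition for integer wave numbers and leading terms of any degree. Sutherland and Yim \cite{SY26} recently applied their test to Dysthe equations, for invariants with regular kernels and $C^3$ quadratic symbols. Mikhailov and Novikov \cite{MN03} classified equations of Benjamin--Ono type by the symmetry approach. These results concern invariants or symmetries of a prescribed form.

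In the normal form theory of Bambusi and Gr\'ebert \cite{BG06}, approximate integrals of order $r$ are obtained on $H^s$ for $s$ large depending on $r$. This is consistent with Theorem~\ref{thm:formal}, where one $s$ must serve for all orders.

Three other ingredients have classical sources. The expansion in Lemma~\ref{lem:amp}, and the use of conservation laws to derive it, are analogues of the soft emission theorems of Low \cite{L58} and Weinberg \cite{W65}. Lemma~\ref{lem:war} is a localized variant of Segal's work on Waring's problem with non-integer exponents \cite{S34}, and its proof follows the method of Davenport and Heilbronn \cite{DH46}. The doubling argument in Section~5 goes back to Hyers \cite{H41}.

\section{Derivation of \eqref{eqn:soft}}

Let $\alpha<0$. Put $p=k_{[n]}=-q$ and $\nu=\omega_{[n]}$, so that $\nu\to-\omega(q)\ne0$. Sums below run over nonempty proper subsets $T\subset[n]$, with $T'=[n]\setminus T$. By \eqref{eqn:rec} and \eqref{eqn:den},
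\begin{equation}
\begin{gathered}
u_Tu_{T'}=O(\Lambda K^{-\alpha})\quad(2\le|T|\le n-2),\\
u_{[n]\setminus\{j\}}=-\Lambda k_j\nu^{-1}(A(\xi)+o(1)).
\end{gathered}
\label{eqn:b1}
\end{equation}
Let $Z$ be the sum of $u_{T_1}u_{T_2}u_{T_3}$ over unordered partitions of $[n]$ into three nonempty sets. A trivalent tree with $n$ leaves has $n-2$ internal vertices, so
\[
Z=\Lambda\bigl((n-2)A(\xi)+o(1)\bigr).
\]
We have $\A=\frac12\sum u_Tu_{T'}$, and we put $X=\frac12\sum m(k_T)u_Tu_{T'}$. The recursion \eqref{eqn:rec} reads
\begin{equation}
\omega_Tu_T=k_T\bigl(m(k_T)u_T+g_T\bigr),
\label{eqn:b2}
\end{equation}
which also holds for singletons, where $g_T=0$.

Multiply \eqref{eqn:b2} by $u_{T'}$ and sum. Since $\sum k_Tg_Tu_{T'}=2pZ$, symmetrization in $T,T'$ gives the momentum balance
\[
\nu\A=\tfrac12\sum\bigl(\omega(k_T)-\omega(k_T-p)\bigr)u_Tu_{T'}+2pZ.
\]
By (A1) and (A2), the difference in parentheses is $p(1+\alpha)m(k_T)+o(1/K)$. All the products $u_Tu_{T'}$ are $O(\Lambda K)$. Hence
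\begin{equation}
\nu\A=p(1+\alpha)X+2pZ+o(\Lambda).
\label{eqn:b3}
\end{equation}

Next multiply \eqref{eqn:b2} by $m(k_{T'})u_{T'}+g_{T'}=\omega_{T'}u_{T'}/k_{T'}$ and sum. Since $\sum\omega_Tu_Tg_{T'}=\nu Z$, symmetrization gives the energy balance
\[
\nu(X+Z)=\frac12\sum\Bigl[p\,\frac{\omega_T\omega_{T'}}{k_Tk_{T'}}
+\omega_T\bigl(m(k_T)-m(k_T-p)\bigr)\Bigr]u_Tu_{T'}.
\]
The bracket is $O(K^{2\alpha})$, so the sets with $2\le|T|\le n-2$ contribute $O(\Lambda K^\alpha)=o(\Lambda)$. If $T$ or $T'$ is $\{j\}$, the bracket equals $p(1+\alpha)m(k_j)^2(1+o(1))$. By \eqref{eqn:b1},
\[
X=-Z-\frac{p(1+\alpha)}{\nu^2}\Lambda K^{1+2\alpha}\bigl(A(\xi)\Sigma(\xi)+o(1)\bigr)+o(\Lambda).
\]
Substituting this in \eqref{eqn:b3} gives \eqref{eqn:soft}.

\section{Proof of Lemma~\ref{lem:war}}

Write $\mathrm{e}(x)=e^{2\pi ix}$. We use van der Corput's estimate \cite[Theorems 5.9, 5.11 and 5.13]{T86}: if $r\ge2$, $f$ is real and smooth, and $\lambda\le|f^{(r)}|\le C\lambda$ on an interval of length $O(K)$, then the sum over the integers of that interval satisfies
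\begin{equation}
\Bigl|\sum\mathrm{e}(f(k))\Bigr|\lesssim K\lambda^{1/(2^r-2)}+K^{1-2^{2-r}}\lambda^{-1/(2^r-2)}.
\label{eqn:vdc}
\end{equation}

We may assume $\eta<\min|\xi_j|$. Take smooth $\chi_j\ge0$ supported in $(\xi_j-\eta,\xi_j+\eta)$ with $\chi_j(\xi_j)>0$, and smooth $\chi\ge0$ supported in $(0,1)$ with integral $1$. It suffices to show that
\[
\mathcal N=K^B\sum_{k_1+\cdots+k_L=N}\chi\Bigl(K^B\Bigl(\sum_j\omega(k_j)-E\Bigr)\Bigr)\prod_j\chi_j(k_j/K)
\]
is positive. Fourier inversion gives
\[
\mathcal N=\int_\Rset\int_{-1/2}^{1/2}\hat\chi(K^{-B}t)\,\mathrm{e}(-\theta N-tE)\prod_jS_j(\theta,t)\,\d\theta\,\d t,
\]
where $S_j(\theta,t)=\sum_k\chi_j(k/K)\,\mathrm{e}(\theta k+t\omega(k))$. The range $|t|>K^{B+1}$ contributes less than any power of $K$, by the decay of $\hat\chi$.

Suppose that $K^{-1/2-\alpha}\le|t|\le K^{B+1}$. Choose $r\ge2$ so that $\lambda=|t|K^{1+\alpha-r}$ lies in $[K^{-3/2},K^{-1/2}]$. This $r$ is bounded in terms of $B$ and $\alpha$. As $\alpha\notin\Zset$, (A1) shows that $|t\omega^{(r)}|$ is of exact order $\lambda$ on the range of summation. Since $2^{2-r}>\frac32(2^r-2)^{-1}$, estimate \eqref{eqn:vdc} and partial summation give $S_j=O(K^{1-c})$ uniformly in $\theta$, with $c=c(B,\alpha)>0$. So this range contributes $O(K^{B+L-cL})$, which is $o(K^{L-2-\alpha})$ if $cL>B+2+\alpha$.

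Finally suppose that $|t|\le K^{-1/2-\alpha}$, so that $t\omega'=O(K^{-1/2})$. By Poisson summation and integration by parts, $S_j$ equals $KI_j(K\theta,K^{1+\alpha}t)$ up to an error smaller than any power of $K$, where
\[
I_j(a,a')=\int\chi_j(x)\,\mathrm{e}\bigl(ax+a'K^{-1-\alpha}\omega(Kx)\bigr)\d x.
\]
On the supports, $K^{-1-\alpha}\omega(Kx)\to\omega_0(x)$ with all derivatives, and $\omega_0''\ne0$. Hence $|I_j|\lesssim(1+|a|+|a'|)^{-1/2}$ uniformly in $K$. For $L\ge5$, dominated convergence shows that this range contributes $K^{L-2-\alpha}(\mathfrak d+o(1))$, uniformly in $(N,E)$. Here $\mathfrak d$ is the value at $(\sum\xi_j,\sum\omega_0(\xi_j))$ of the continuous density of the image of the measure $\prod\chi_j(x_j)\,\d x_j$ under the map
\[
x\mapsto\Bigl(\sum x_j,\ \sum\omega_0(x_j)\Bigr).
\]
This map is a submersion at $(\xi_1,\ldots,\xi_L)$, so $\mathfrak d>0$. Thus $\mathcal N>0$ for large $K$.\qed

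\end{document}
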